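\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Quasiconformal rigidity of rank 2 distributions\\ and of free Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every quasiconformal homeomorphism between equiregular rank 2 distributions whose Tanaka symbols are not of Goursat type is a $C^\infty$ diffeomorphism. The metric classification of these distributions therefore coincides with the smooth one, and the Cartan tensor and the generalized Wilczynski invariants are quasiconformal invariants. The same smoothness theorem holds for distributions of higher rank with free non-abelian symbol. In particular, the regularity conjecture of Ottazzi and Warhurst holds for all Carnot groups with two generators and for all free Carnot groups. In arbitrary rank we reduce this conjecture, and its version for non-flat distributions, to a Liouville theorem for globally defined maps.
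\end{abstract}

\section{Introduction}

The local equivalence problem for rank 2 distributions goes back to \'E.~Cartan \cite{cartan}, who solved it for the small growth vector $(2,3,5)$. Following Agrachev's approach through abnormal extremals, Doubrov and Zelenko \cite{dz09} constructed canonical frames in all higher dimensions under the assumption of maximal class. In \cite{dz13} they classified the most symmetric distributions with nonzero generalized Wilczynski invariants. Day and Zelenko \cite{dayzel} proved that maximality of class is automatic for equiregular distributions with five-dimensional cube.

These constructions use derivatives of high order. On the other hand, a bracket generating distribution $D$ defines a Carnot--Carath\'eodory distance $d$, which up to a local bi-Lipschitz change does not depend on the Euclidean structure chosen on $D$. In the spirit of Gromov \cite{gromov}, one asks how much of $D$ this metric space remembers. We show that for the distributions above it remembers everything, including the smooth structure of the manifold.

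All distributions below are smooth, bracket generating and equiregular, i.e.\ the powers $D^1=D$, $D^{j+1}=D^j+[D,D^j]$ have constant rank. The \emph{Tanaka symbol} of $D$ at $q$ is the graded nilpotent Lie algebra $\bigoplus_j D^j(q)/D^{j-1}(q)$. It may depend on $q$. The corresponding simply connected group $G_q$ is a Carnot group.

\begin{definition}
A homeomorphism $f$ of metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d'(f(x),f(y))\le\eta(t)\,d'(f(x),f(z))$. It is \emph{quasiconformal} if it is quasisymmetric near every point.
\end{definition}

This class contains the locally bi-Lipschitz homeomorphisms. For domains in a Carnot group it contains all maps that are quasiconformal in the usual metric sense \cite{hk}.

\begin{definition}
A symbol $\g=\g_1\oplus\dots\oplus\g_s$ with $\dim\g_1=2$ is of \emph{Goursat type} if some nonzero element of $\g_1$ commutes with $[\g,\g]$.
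\end{definition}

These are the model filiform algebras, i.e.\ the symbols of the canonical distributions on the jet spaces $J^k(\R,\R)$. There is exactly one in each dimension. Our main result is the following

\begin{theorem}\label{main}
Let $D$ be a distribution on $M$ such that either
\begin{enumerate}
\item[(a)] $D$ has rank $2$ and its symbol is nowhere of Goursat type (for example, $\dim D^3=5$), or
\item[(b)] $D$ has rank at least $3$ and its symbol is free nilpotent of step at least $2$.
\end{enumerate}
Let $D'$ be any distribution on a manifold $M'$. Then every quasiconformal homeomorphism $M\to M'$ is a $C^\infty$ diffeomorphism carrying $D$ to $D'$.
\end{theorem}

The Goursat type must be excluded. If $g^{(k)}$ is Lipschitz, then adding the $k$-jet of $g$ is a bi-Lipschitz transformation of $J^k(\R,\R)$, and it need not be differentiable.

Theorem \ref{main} follows from two other theorems. Call a transformation of a Carnot group \emph{affine} if it is the composition of a graded automorphism and a left translation.

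\begin{theorem}\label{liouville}
Let $G$ be either a Carnot group with two generators which is not of Goursat type, or a free Carnot group of rank at least $3$ and step at least $2$. Then every quasisymmetric homeomorphism $G\to G$ is affine.
\end{theorem}

A Carnot group is of \emph{finite type}, or \emph{rigid}, if its Tanaka prolongation is finite-dimensional.

\begin{theorem}\label{transfer}
Let $D$ be a distribution of any rank on $M$. Assume that for every $q\in M$ the group $G_q$ is of finite type and all its quasisymmetric homeomorphisms are affine. Then the conclusion of Theorem \ref{main} holds for $D$.
\end{theorem}

The \emph{regularity conjecture}, which originates in the work of Ottazzi and Warhurst \cite{ow} (see \cite{kmx}), asserts that quasiconformal maps between domains of a rigid Carnot group are smooth. A conjecture of Xie (see \cite{kmx}) asserts that quasisymmetric homeomorphisms of a Carnot group other than a Euclidean space or a Heisenberg group are bi-Lipschitz.

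\begin{corollary}\label{conj}
Both conjectures hold for all Carnot groups with two generators and for all free Carnot groups.
\end{corollary}

Next, let $D_{(r_1,\dots,r_{n-3})}$, $n\ge5$, be the distribution in $\R^n$ associated with the Monge equation
\[
z'=\bigl(y^{(n-3)}\bigr)^2+r_1\bigl(y^{(n-4)}\bigr)^2+\dots+r_{n-3}\,y^2 .
\]
For fixed $n$ these distributions have the same symbol, with five-dimensional cube. As in \cite{dz13}, the tuple $(r_i)$ is \emph{exceptional} if the roots of $\lambda^{2(n-3)}+\sum_i(-1)^ir_i\lambda^{2(n-3-i)}$ form an arithmetic progression. Combining Theorem \ref{main} with \cite{cartan} and \cite[Theorem 2]{dz13}, we get

\begin{corollary}
A $(2,3,5)$-distribution is locally quasiconformally equivalent to its nilpotent approximation if and only if its Cartan tensor vanishes. For non-exceptional tuples, $D_{(r_1,\dots,r_{n-3})}$ and $D_{(\tilde r_1,\dots,\tilde r_{n-3})}$ are locally quasiconformally equivalent if and only if $\tilde r_i=c^{2i}r_i$ for some $c\neq0$ and all $i$.
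\end{corollary}

Let us compare these results with earlier work. Pansu \cite{pansu} proved rigidity for groups whose graded automorphisms are all conformal, such as the quaternionic Heisenberg groups. Capogna and Cowling \cite{cc} proved that $1$-quasiconformal maps of Carnot groups are smooth. Scarcity of automorphisms is also the source of the examples in \cite{low} of groups that are not quasiconformally equivalent to their tangent cones. Kleiner, M\"uller and Xie \cite{kmxflag} treated the Iwasawa groups of $\mathrm{GL}_n$, where the maps preserve foliations.

For general rigid groups, smoothness of contact maps is known if they are assumed to be $C^2$ \cite{ow}, or $C^1$ in the Euclidean sense. The latter is due to Austin \cite{austin} for the flat $(2,3,5)$-distribution and to Lelmi \cite{lelmi} in general. A quasiconformal map, however, is a priori only H\"older continuous in the Euclidean sense. To our knowledge, Theorems \ref{main} and \ref{liouville} are new already for bi-Lipschitz maps of the flat $(2,3,5)$-distribution. There the group of graded automorphisms is all of $\mathrm{GL}_2(\R)$, which preserves neither a conformal structure nor a horizontal line.

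The main new ingredient is the following. For a map $\vf$ with Pansu differential $\hat A$ and a graded automorphism $\hat B$, the determinant $\det(\hat A-\hat B)$ satisfies a degree formula, as in the Lefschetz fixed point theory. We show that, in the absence of invariant horizontal lines, a linear combination of these determinants has a strict nondegenerate minimum at the identity. This gives a Caccioppoli inequality, although no variational problem is present.

Several tools are borrowed. The mollification by centers of mass in Lemma \ref{degree} is due to Kleiner, M\"uller and Xie \cite{kmx}, and that lemma can also be deduced from their approximation theorem. Conjugating translations by the unknown map is the integrated form of the idea of \cite{austin,lelmi}. The compactness arguments follow the pattern of elliptic regularity theory, as in \cite{campanato,evans}.

The plan is as follows. Section \ref{prelim} is preparatory. Section \ref{redsec} proves Theorem \ref{liouville} when the graded automorphisms preserve a horizontal line. Sections \ref{degsec} and \ref{coersec} prepare the remaining cases, which are completed in section \ref{liousec}. Theorems \ref{transfer} and \ref{main} are proved in section \ref{transsec}.

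\section{Carnot groups and their infinitesimal symmetries}\label{prelim}

Let $G$ be a Carnot group with Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$. Put $n=\dim\g\geq2$, $m=\dim\g_1$ and $\nu=\sum_j j\dim\g_j$. We identify $G$ with $\g=\R^n$ by the exponential map, so that Lebesgue measure is a Haar measure. We write $\delta_r$ for the dilations, $|x|$ for the Euclidean norm, $\|x\|=d(0,x)$ and $\mathbb B_T=\{\|x\|<T\}$. Let $X_1,\dots,X_m$ be the left-invariant fields given by a basis of $\g_1$, and let $x^1,\dots,x^m$ be the dual coordinates. Vector fields are regarded as maps to $\R^n$.

For fixed $g\in G$, the $\g_j$-component of $x^{-1}gx$ is $O\bigl((1+\|x\|)^{j-1}\bigr)$. Hence
\begin{equation}\label{sublin}
d(gx,x)\le C_g(1+\|x\|)^{1-1/s}.
\end{equation}

Graded automorphisms are determined by their restrictions to $\g_1$. These restrictions form a real algebraic subgroup $G_0\subset\mathrm{GL}_m(\R)$ containing all nonzero scalars. For $A\in G_0$ let $\hat A$ be the corresponding automorphism and put $J(A)=\det\hat A$. The entries of $\hat A|_{\g_j}$ are homogeneous polynomials of degree $j$ in $A$. For $K>1$ let
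\[
\mathcal C_K=\{A\in G_0:\ J(A)>0,\ |A|\,|A^{-1}|\le K\},
\]
where $|A|$ is the operator norm. On this cone $J(A)$ is comparable to $|A|^\nu$.

We use the following known facts about a quasisymmetric homeomorphism $\vf$ between Carnot groups.

\begin{enumerate}
\item[(Q1)] One can take $\eta(t)=C\max(t^a,t^{1/a})$ for some $a\in(0,1]$. Inverses and compositions of quasisymmetric maps are quasisymmetric \cite[Chapters 10, 11]{heinonen}.
\item[(Q2)] The map $\vf$ is absolutely continuous in measure and on almost every integral line of each $X_i$. For almost every $x$, the maps $z\mapsto\delta_r^{-1}\bigl(\vf(x)^{-1}\vf(x\,\delta_rz)\bigr)$ converge locally uniformly as $r\to0$ to a graded isomorphism $\hat A(x)$. The volume derivative of $\vf$ is $|\det\hat A|$ \cite{pansu}.
\item[(Q3)] If $G_0$ preserves a proper nonzero subspace of $\g_1$, then every quasisymmetric homeomorphism of $G$ is bi-Lipschitz \cite{lx}.
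\end{enumerate}

For $\vf\colon G\to G$ it follows that $|A|\,|A^{-1}|$ is bounded, that $A\in L^\nu_{\rm loc}$, and that in the weak sense
\begin{equation}\label{contact}
X_i\vf=\sum_{j=1}^mA_{ji}\,X_j\circ\vf,\qquad A_{ji}=X_i\vf^j .
\end{equation}
If $\vf$ preserves orientation, then so do its blow-ups, and $A(x)\in\mathcal C_K$ almost everywhere for some $K$. If two such maps $\vf_1,\vf_2$ have the same $A$, then $\vf_1(x)\vf_2(x)^{-1}$ has zero horizontal derivatives, so the maps differ by a left translation.

By \cite{dr,ow}, $G$ is of infinite type if and only if $\operatorname{rank}\ad X\le1$ for some nonzero $X\in\g_1\otimes\mathbb C$. For $m=2$ such an $X$ commutes with $[\g,\g]$, and so do its real and imaginary parts. Thus for $m=2$ infinite type means Goursat type. For a non-abelian free group the rank of $\ad X$ is at least $m-1$. Hence all groups in Theorem \ref{liouville} are of finite type.

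For a group of finite type, the smooth infinitesimal symmetries of the horizontal distribution on any domain form a fixed finite-dimensional space of polynomial vector fields \cite{tanaka,ow}.

\begin{lemma}\label{linear}
Let $G$ be of finite type and let $\Xi$ be a locally integrable vector field on a domain in $G$. Assume that, in the weak sense and modulo horizontal fields, each $[X_i,\Xi]$ equals a polynomial field of degree at most $\ell$. Then $\Xi$ is polynomial, of degree bounded in terms of $\ell$ and $G$.
\end{lemma}

\begin{proof}
Let $Z_1,Z_2,\dots$ be arbitrary right-invariant fields with values at $0$ in $\g_1$. The operators $\ad Z_j$ commute with $\ad X_i$, preserve horizontal fields, and lower the weighted degree of polynomial fields. So for $a$ large, $\Xi'=\ad Z_1\cdots\ad Z_a\,\Xi$ is a weak infinitesimal symmetry. Averaging its left translates with a smooth kernel exhibits it locally as a limit of smooth symmetries. Hence $\Xi'$ is itself one of the polynomial symmetries.

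After increasing $a$ by an amount depending only on $G$, we get $\Xi'=0$. Thus the coefficients of $\Xi$ in a left-invariant frame are annihilated by all products of $a$ fields $Z_j$. By homogeneity, every partial derivative of weighted order at least $a$ is a combination, with polynomial coefficients, of products of at least $a$ such fields. The lemma follows.
\end{proof}

\section{Groups with an invariant horizontal line}\label{redsec}

In this section $m=2$. Let $\mathfrak n=\R X_1\oplus[\g,\g]$ be the ideal generated by $X_1$, so that $\exp\mathfrak n$ is the zero set of the coordinate $x^2$. The next lemma is a form of the Mautner phenomenon. Related arguments appear in \cite{lx}.

\begin{lemma}\label{mautner}
A Lipschitz function $F$ on $G$ with $X_1F=0$ depends only on the coordinate $x^2$.
\end{lemma}

\begin{proof}
The function $\ell(g)=\sup_x|F(xg)-F(x)|$ is continuous, symmetric and subadditive. Its zero set is a closed subgroup, whose Lie algebra $\h$ contains $X_1$. It suffices to show that $\h$ is an ideal.

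Otherwise its normalizer $\h_1$ is a proper subalgebra, and by nilpotency some $Z\notin\h_1$ normalizes $\h_1$. For $X\in\h$ and $t\to\infty$ consider
\[
g_t=e^{Z/t}e^{tX}e^{-Z/t}=\exp\bigl(tX+[Z,X]+O(1/t)\bigr).
\]
All terms in the last exponent lie in $\h_1$, and $\h$ is an ideal of $\h_1$. Hence $g_t\in\exp([Z,X]+O(1/t))\exp\h$. Since $\ell(g_t)\le2\ell(e^{Z/t})\to0$, we get $\ell(e^{[Z,X]})=0$ for all $X\in\h$. So $Z\in\h_1$, a contradiction.
\end{proof}

\begin{proposition}\label{reducible}
Assume that $m=2$, that $G$ is not of Goursat type, and that $G_0$ preserves a line in $\g_1$. Then every quasisymmetric homeomorphism $f$ of $G$ is affine.
\end{proposition}

\begin{proof}
Let the invariant line be $\R X_1$. By (Q3), $f$ is bi-Lipschitz. Its component $f^2$ satisfies $X_1f^2=0$. By Lemma \ref{mautner}, $f^2=b(x^2)$, where $b$ is Lipschitz and $b'\ne0$ almost everywhere.

The Heisenberg quotient of $G$ provides a polynomial $z$ with $X_1z=0$ and $X_2z=x^1$. By \eqref{contact}, the function $w=z\circ f$ satisfies $X_1w=0$ and $X_2w=f^1b'(x^2)$. Therefore, in the weak sense,
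\[
X_1^s\bigl(f^1b'(x^2)\bigr)=\bigl((\ad X_1)^sX_2\bigr)w=0 .
\]
So $f^1$ is a polynomial on almost every integral line of $X_1$. Being Lipschitz, it is affine there. By \eqref{sublin} its slope is the same number $a\ne0$ on all these lines. Applying Lemma \ref{mautner} again, we get $f^1=ax^1+c(x^2)$ with $c$ Lipschitz.

Thus $A$ is invariant under left translations by $\exp\mathfrak n$. Hence $f(gx)=\sigma(g)f(x)$ for $g\in\exp\mathfrak n$, where $\sigma$ is a continuous endomorphism of $\exp\mathfrak n$. Define a locally Lipschitz family of operators on $\mathfrak n$ by
\[
S(t)=\Ad_{f(e^{tX_2})}^{-1}\circ\,\sigma_*\circ\Ad_{e^{tX_2}} .
\]
Then $f(e^{tX_2}e^Z)=f(e^{tX_2})e^{S(t)Z}$ for $Z\in\mathfrak n$, so $S(t)X_1=aX_1$. The curve $f(e^{tX_2})$ has velocity $c'X_1+b'X_2$. Put $Z_j=(\ad X_2)^{j-1}X_1$ and $v_j=S(t)Z_j$. Differentiating $S$, we obtain
\begin{equation}\label{recur}
v_1=aX_1,\qquad v_{j+1}=v_j'+[c'X_1+b'X_2,\,v_j],\qquad v_{s+1}=0 .
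\end{equation}

Suppose that some $v_j$ takes values in a single layer $\g_p$. By \eqref{recur}, the $\g_p$-components of $v_{j+1},v_{j+2},\dots$ are its successive derivatives, so $v_j$ is a polynomial in $t$. Applied to $v_2=ab'Z_2$, this shows that the bounded function $b'$ is constant.

If $X_1$ commuted with all $Z_j$, then $X_2$ and the $Z_j$ would span $\g$, and $\g$ would be of Goursat type. So there is a least $p$ with $[X_1,Z_p]\neq0$. Then
\[
v_{p+1}=a(b')^{p}Z_{p+1}+a(b')^{p-1}c'\,[X_1,Z_p]\in\g_{p+1}.
\]
Hence $c'$ is a bounded polynomial too. So $A$ is constant and $f$ is affine.
\end{proof}

\section{The degree formula and Lefschetz integrands}\label{degsec}

Now $G$ is any Carnot group. For $B\in G_0$ with $\det(I-\hat B)\neq0$ put
\[
Q_B(A)=\frac{\det(\hat A-\hat B)}{\det(I-\hat B)} .
\]
This is a polynomial of degree at most $\nu$ in $A$, and $Q_B(I)=1$. The map $\tau_B(x)=x\cdot(\hat Bx)^{-1}$ is block triangular with respect to the layers, with diagonal part $I-\hat B$. So it is a polynomial diffeomorphism of $G$ with Jacobian $\det(I-\hat B)$. Put
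\[
\pi_B(x,y)=\tau_B^{-1}\bigl(y\cdot(\hat Bx)^{-1}\bigr).
\]
Then $\pi_B(x,x)=x$. Fix a function $\zeta\in C_c^\infty(\mathbb B_2)$ with $\zeta\ge0$ and $\zeta=1$ on $\mathbb B_1$.

\begin{lemma}\label{degree}
If a quasisymmetric homeomorphism $\vf$ of $G$ is uniformly close enough to the identity on $\mathbb B_3$, depending only on $B$, then
\begin{equation}\label{degform}
\int_{\mathbb B_2}\zeta\bigl(\pi_B(x,\vf(x))\bigr)\,Q_B(A(x))\,dx=\int\zeta(x)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
First let $\vf$ be any smooth map, and let $M(x)$ be its differential in the left trivialization. The differential of $x\mapsto\vf(x)(\hat Bx)^{-1}$ in this trivialization is $\Ad_{\hat Bx}(M-\hat B)$, and $\det\Ad=1$. So the Jacobian of $x\mapsto\pi_B(x,\vf(x))$ is $\det(M-\hat B)/\det(I-\hat B)$. This map is close to the identity, so it has degree one over $\operatorname{supp}\zeta$. This proves \eqref{degform} for smooth maps, with $M$ in place of $\hat A$.

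In general we mollify as in \cite{kmx}. Let $\mu$ be a smooth even probability density supported in $\mathbb B_1$. Define $\vf_\rho(x)$ as the solution $c$ of
\[
\int\log\bigl(c^{-1}\vf(x\,\delta_\rho z)\bigr)\mu(z)\,dz=0 .
\]
Solving layer by layer, we see that $c$ is a polynomial in finitely many integrals $\int p(\vf(x\,\delta_\rho z))\mu(z)\,dz$, with $p$ polynomial. So $\vf_\rho$ is smooth, and $\vf_\rho\to\vf$ locally uniformly. Moreover, the differential of $\vf_1$ at $0$ depends continuously on $\vf\in C^0(\overline{\mathbb B}_2)$ and is bounded on bounded sets of maps. The construction commutes with left translations and with rescaling, and it fixes graded automorphisms.

Fix $x$ and $R>0$, and apply the construction at scale $1$ to the map $z\mapsto\delta_R^{-1}(\vf(x)^{-1}\vf(x\,\delta_\rho z))$. Let $M_{\rho,R}$ be the left-trivialized differential of the result at $0$. The differential of $\vf_\rho$ at $x$ is then $M_\rho=\delta_RM_{\rho,R}\,\delta_\rho^{-1}$. Since $\hat B$ commutes with dilations,
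\[
\det(M_\rho-\hat B)=\det(\delta_{R/\rho}M_{\rho,R}-\hat B).
\]
Taking $R=\rho$ and using (Q2), we see that this determinant tends to $\det(\hat A(x)-\hat B)$ for almost every $x$.

Taking instead $R=\operatorname{diam}\vf(x\mathbb B_{2\rho})$ makes $M_{\rho,R}$ bounded. By quasisymmetry,
\[
|\det(M_\rho-\hat B)|\le C\bigl(1+(R/\rho)^\nu\bigr)\le C\Bigl(1+\rho^{-\nu}\int_{x\mathbb B_\rho}|J(A)|\Bigr).
\]
The right side converges in $L^1_{\rm loc}$ as $\rho\to0$. So the determinants converge in $L^1_{\rm loc}$, and \eqref{degform} passes to the limit.
\end{proof}

Let $\mathcal N$ be the linear span of the functions $Q_B$ on $G_0$. We call its elements \emph{Lefschetz integrands}. Put
\[
\Lambda(A)=\det(I-\hat A)=\sum_k(-1)^k\tr\bigl(\hat A\,|\,{\textstyle\bigwedge^k}\g\bigr).
\]
The admissible $B$ are dense in $G_0$, and $\mathcal N$ is finite-dimensional. Hence $\mathcal N$ is the span of all translates $A\mapsto\Lambda(BA)$, $B\in G_0$. Expanding $\Lambda(tA)$ in powers of $t$ shows that $\mathcal N$ contains $1$, $\tr A$ and $J$. Put
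\[
\Phi(A)=|A-I|^2+|A-I|^\nu,\qquad \Phi_1(A)=|A-I|+|A-I|^\nu .
\]

\begin{definition}
The group $G$ is \emph{coercive} if for every $K$ there is $W\in\mathcal N$ with $W(I)=0$ and $W\ge\Phi$ on $\mathcal C_K$.
\end{definition}

\begin{lemma}\label{cacc}
Let $G$ be coercive. Let $\vf$ be a quasisymmetric homeomorphism of $G$ with $A\in\mathcal C_K$ almost everywhere, and put $\psi(x)=\vf(x)-x\in\R^n$. If $\sup_{\mathbb B_3}|\psi|$ is small enough, then
\begin{equation}\label{caccineq}
\int_{\mathbb B_1}\Phi(A)\le C\int_{\mathbb B_3}\bigl(|\psi|^2+|\psi|\,\Phi_1(A)\bigr).
\end{equation}
The constant and the required smallness depend only on $G$ and $K$.
\end{lemma}

\begin{proof}
Since $W(I)=0$, we can write $W=\sum c_B(Q_B-1)$ as a finite sum. By \eqref{degform},
\[
\int\zeta\,(Q_B(A)-1)=-\int_{\mathbb B_2}\bigl(\zeta(\pi_B(x,x+\psi))-\zeta(x)\bigr)Q_B(A).
\]
Expand the bracket to first order in $\psi$ and use $|Q_B-1|\le C\Phi_1$. We obtain
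\begin{equation}\label{first}
\int\zeta\,W(A)=\int\ell\cdot\psi+O\Bigl(\int_{\mathbb B_2}|\psi|^2+|\psi|\Phi_1(A)\Bigr),
\end{equation}
where $\ell\in C^\infty_c(\mathbb B_2,\R^n)$ does not depend on $\vf$.

To cancel the linear term, apply \eqref{first} also to the inverse map. Its displacement $\tilde\psi$ and its differential $\tilde A$ satisfy $\tilde\psi\circ\vf=-\psi$ and $\tilde A\circ\vf=A^{-1}\in\mathcal C_K$. Also $\vf^{-1}(\mathbb B_2)\subset\mathbb B_3$. On $\mathcal C_K$ we have
\[
|J(A)-1|+J(A)\Phi_1(A^{-1})\le C\Phi_1(A).
\]
Let $\mathcal E$ be the integral on the right side of \eqref{caccineq}. By a change of variables, the error term in \eqref{first} for $\vf^{-1}$ is $O(\mathcal E)$, and
\[
\int\ell\cdot\tilde\psi=-\int(\ell\circ\vf)\cdot\psi\,J(A)=-\int\ell\cdot\psi+O(\mathcal E).
\]
Adding the two identities gives $\int\zeta W(A)+\int\zeta W(\tilde A)=O(\mathcal E)$. Since $W\ge\Phi\ge0$, the lemma follows.
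\end{proof}

\section{Existence of coercive integrands}\label{coersec}

The goal of this section is the following

\begin{proposition}\label{coercive}
Let $G$ be as in Theorem \ref{liouville}. If $m=2$, assume in addition that $G_0$ preserves no line. Then $G$ is coercive.
\end{proposition}

Let $m=2$. Then $\dim\g_3=2$. Indeed, $\g_3\ne0$, and if $\dim\g_3=1$ then the centralizer of $\g_2$ in $\g_1$ is an invariant line. The traceless part of the Lie algebra of $G_0$ is neither a nilpotent line nor a Borel subalgebra, since each of these has a unique invariant line. So only three cases remain.
\begin{enumerate}
\item[(i)] The traceless part is $0$ or $\mathfrak{so}_2$. Then $G_0$ is compact modulo scalars and preserves a conformal structure on $\g_1$.
\item[(ii)] $G_0=\mathrm{GL}_2(\R)$.
\item[(iii)] In a suitable basis, $G_0$ consists of all invertible diagonal and antidiagonal matrices.
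\end{enumerate}
For free groups $G_0=\mathrm{GL}_m(\R)$.

In cases (ii) and (iii), and for free groups, $\bigwedge\g$ is a sum of absolutely irreducible representations of $G_0$. We say that such a representation \emph{occurs} if its character has a nonzero coefficient in $\Lambda$. By the density theorem, $\mathcal N$ contains all matrix coefficients of every representation that occurs.

\subsection{Representations with even weights}

In cases (ii) and (iii) the algebra $\g=\bigoplus\g_{a,b}$ is bigraded by the degrees in $X_1$ and $X_2$. The interchange of $X_1$ and $X_2$ is an automorphism. Put
\[
P(x,y)=\Lambda(\diag(x,y))=\prod(1-x^ay^b)^{\dim\g_{a,b}},\qquad \widetilde P=(1-y/x)P .
\]
Let $\Delta(u)$, $u=xy$, be the sum of the terms of $P$ with equal degrees in $x$ and $y$. It has constant term $1$ and degree $\nu/2\ge5$.

\begin{lemma}\label{even}
In case (ii), $\widetilde P$ contains a monomial $x^ay^b$ with $a>b$ and $a,b$ even.

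In case (iii), $P$ contains a monomial $x^ay^b$ with $a-b$ positive and even, and a monomial $(xy)^j$ with $0<j<\nu/2$. They can be chosen so that $b$ is even or $j$ is odd.
\end{lemma}

\begin{proof}
Put $Y_i=(\ad X_1)^iX_2$. Let $k\ge2$ be maximal with $Y_k\ne0$, and let $U$ be the span of $Y_0,\dots,Y_k$. The parts of $\g$ of degrees $0$, $1$, $2$ in $X_2$ are $\R X_1$, $U$ and $[U,U]$. Let $\mathcal R$ be the kernel of the bracket $\bigwedge^2U\to\g$. Let $R(x)$ be its Poincar\'e polynomial with respect to the degree in $X_1$. Then
\begin{equation}\label{expansion}
P=(1-x)-(1-x^{k+1})\,y+(1-x)R(x)\,y^2+O(y^3).
\end{equation}

We first show that $\Delta$ has a term $u^j$ with $0<j<\nu/2$. Note that $[Y_0,Y_1]\neq0$. If $\g_{2,2}=0$, then $R=x^2+O(x^3)$, and \eqref{expansion} gives $j=2$. If $\g_{2,2}\neq0$, then $(1-u)(1-u^2)$ divides $P$, and hence it divides $\Delta$. So $\Delta$ has a double root at $1$ and cannot be a binomial. We now distinguish three possibilities.

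\emph{1. $\mathcal R\ne0$.} The space $\mathcal R$ is invariant under $\ad X_1$, so its part of top degree is annihilated by $\ad X_1$. This operator acts on $U$ as the raising operator of the $\mathfrak{sl}_2$-module $S^k$, and $\bigwedge^2S^k=\bigoplus_{i\ge0}S^{2k-2-4i}$. So its kernel in $\bigwedge^2U$ lies in the odd degrees $2k-1-2i\ge k$. Thus $\deg R=2l-1\ge k$ with $l\ge2$. By \eqref{expansion}, the monomial $x^{2l}y^2$ appears both in $P$ and in $\widetilde P$.

\emph{2. $\mathcal R=0$ and $k\ge3$.} Then $[Y_1,Y_3]\ne0$, so $1-x^4y^2$ divides $P$. Let $F$ be $P$ or $\widetilde P$, and write $F=(1-x^4y^2)F_1$. Denote by the superscript ``ev'' the sum of the terms with both exponents even. Then $F^{\rm ev}=(1-x^4y^2)F_1^{\rm ev}$, and $F_1^{\rm ev}$ has constant term $1$. The maximum of $a-b$ over the monomials $x^ay^b$ of a Laurent polynomial is additive under products. So it is at least $2$ for $F^{\rm ev}$.

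\emph{3. $\mathcal R=0$ and $k=2$.} Here $Y_3=0$ and $[Y_0,Y_2]\ne0$. This is impossible in case (ii), because the fourth layer of the free Lie algebra on two generators is irreducible under $\mathrm{GL}_2$.

In case (iii) the relations $(\ad X_1)^3X_2=(\ad X_2)^3X_1=0$ hold. They define the positive part of the affine algebra $A_1^{(1)}$ \cite[Theorem 9.11]{kac}. Its root spaces are one-dimensional, of bidegrees $(i+1,i)$, $(i,i+1)$ and $(i+1,i+1)$, $i\ge0$. Being a symmetric bigraded quotient, $\g$ is the truncation of this algebra at a step $2p-1$ or $2p$. We have $p\ge3$, because $[Y_1,Y_2]\neq0$. So
\[
P=\prod_{i=1}^{p'}(1-u^i)\prod_{i=0}^{p-1}(1-xu^i)(1-yu^i),\qquad p'\in\{p-1,p\}.
\]
By the $q$-binomial theorem, the diagonal part of the second product is $\prod_{i=1}^p(1-u^{p+i})/(1-u^i)$. Therefore $\Delta$ equals $\prod_{i=1}^p(1-u^{p+i})$, possibly divided by $1-u^p$. In both cases $\Delta$ contains $u^{p+1}$ and $u^{p+2}$ and has larger degree. So we can take $j$ odd. Finally, $P$ contains $x^3y$ by \eqref{expansion}.
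\end{proof}

\subsection{Proof of Proposition \ref{coercive}}

We use the following elementary fact about smooth functions on $G_0$, restricted to a compact set containing $I$.

\begin{quote}
$(*)$ Let $V\ge0$ and $V(I)=0$. Let $W'$ vanish at $I$ together with its differential. Assume that $W'>0$ on $\{V=0\}\setminus\{I\}$, and that the Hessian of $W'$ at $I$ is positive definite on the kernel of the Hessian of $V$. Then $W'+tV\ge c|A-I|^2$ for large $t$, with $c>0$.
\end{quote}

In all our cases $J=|\det A|^{\nu/m}$ on $\mathcal C_K$. Hence the Lefschetz integrand
\[
W_0=J-1-\frac{\nu}{m}(\tr A-m)
\]
vanishes at $I$ together with its differential. It tends to $\nu-1$ as $A\to0$, and it is comparable to $|A|^\nu$ for large $A\in\mathcal C_K$. So $W_0\ge c\,\Phi$ outside a compact subset of $\mathcal C_K$.

\smallskip
\emph{Case (i).} Write $A=\varrho O$ with $\varrho>0$ and $O$ orthogonal. Then
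\[
W_0=\bigl(\varrho^\nu-1-\nu(\varrho-1)\bigr)+\tfrac12\nu\varrho\,(2-\tr O)\ge c\,\Phi(A).
\]

\emph{Case (ii).} For $a\geq b$, the coefficient of $x^ay^b$ in $\widetilde P$ is the coefficient in $\Lambda$ of the character of $S^{a-b}\otimes\det^b$. Take $a,b$ from Lemma \ref{even}. Then $\mathcal N$ contains
\[
V(A)=(\det A)^b\int_{|v|=1}\det(v,Av)^2\,|Av|^{a-b-2}\,dv .
\]
This function is nonnegative and vanishes exactly on scalar matrices. The kernel of its Hessian at $I$ also consists of scalars. On scalars $\lambda I\in\mathcal C_K$ we have $W_0=|\lambda|^\nu-1-\nu(\lambda-1)$, which has a strict nondegenerate global minimum at $\lambda=1$. By $(*)$, $W_0+tV\ge c\,\Phi$ on $\mathcal C_K$ for large $t$.

\smallskip
\emph{Free groups with $m\ge3$.} Restrict the polynomial $\Lambda$ to the matrices $\diag(x,y,0,\dots,0)$. This gives the polynomial $P$ of the free group with two generators and the same step. Schur polynomials with more than two rows restrict to zero, and the others restrict to the Schur polynomials in $x,y$.

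So a representation of highest weight $(a,b,0,\dots,0)$ occurs, with $a\ge b\ge2$ both even. For $s\ge3$ this is Lemma \ref{even}, where $b\ne0$ by \eqref{expansion}. For $s=2$ take $(a,b)=(2,2)$, the top term of $P$. For independent vectors $v,w$, this representation is generated by $v^{\otimes(a-b)}\otimes(v\wedge w)^{\otimes b}$. Hence $\mathcal N$ contains
\[
V(A)=\int|Av|^{a-b}\,|Av\wedge Aw|^{b-2}\operatorname{dist}\bigl(Av\wedge Aw,\ \R\,v\wedge w\bigr)^2,
\]
where the integral is over orthonormal pairs $(v,w)$. An operator preserving all planes in $\R^m$ is scalar. So $V$ has the same properties as in case (ii), and we conclude in the same way.

\smallskip
\emph{Case (iii).} Take $a,b,j$ from Lemma \ref{even}. Write the elements of $G_0$ as $\diag(x,y)$ or $\iota\diag(x,y)$, where $\iota$ interchanges $X_1$ and $X_2$. The monomial $(xy)^j$ shows that a one-dimensional representation $\chi$ occurs with $\chi(\diag(x,y))=(xy)^j$ and $\chi(\iota)=\pm1$. By the inequality of arithmetic and geometric means,
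\[
V=jJ-\tfrac\nu2\,\chi+\tfrac\nu2-j
\]
is nonnegative on $\mathcal C_K$. Its zero set there is the compact set $H=\{\chi=1\}\cap\mathcal C_K$, on which $|xy|=1$. The kernel of its Hessian at $I$ is tangent to the curve $\diag(x,1/x)$. Also $V\ge c(1+|A|^\nu)$ outside a compact subset of $\mathcal C_K$.

The monomial $x^ay^b$ shows that the two-dimensional representation with weights $(a,b)$ and $(b,a)$ occurs. Among its matrix coefficients are the following two functions.
\begin{itemize}
\item $F_+$ equals $x^ay^b+x^by^a$ on diagonal matrices and $0$ on antidiagonal ones.
\item $F_-$ equals $0$ on diagonal matrices and $x^ay^b$ on antidiagonal ones.
\end{itemize}
Recall that $a-b$ is even, and that $b$ is even or $j$ is odd. Therefore $F_+=|x|^{a-b}+|x|^{b-a}$ on the diagonal part of $H$. For the same reason $F_-$ is nonzero and of constant sign on the antidiagonal part of $H$. Consider
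\[
W'=2-\tr A+t_1(F_+-2)+t_2F_-+t_3(J-1).
\]
The last term vanishes on $H$. For large $t_1$, the function $W'$ is positive on the diagonal part of $H\setminus\{I\}$ and has a nondegenerate minimum at $I$ along $H$. Next choose $t_2$ so that $W'>0$ on the antidiagonal part of $H$. Finally choose $t_3$ so that $dW'(I)=0$.

Since $|W'|\le C(1+|A|^\nu)$, fact $(*)$ and the growth of $V$ give $W'+tV\ge c\,\Phi$ on $\mathcal C_K$ for large $t$. \qed

\section{Quasisymmetric maps of coercive groups}\label{liousec}

\begin{lemma}\label{translation}
Let $G$ be coercive and of finite type. Let $\vf$ be a quasisymmetric homeomorphism of $G$ with $d(\vf(x),x)\le C(1+\|x\|)^{1-\kappa}$ for some $\kappa\in(0,1)$. Then $\vf$ is a left translation.
\end{lemma}

\begin{proof}
As $R\to\infty$, the maps $\delta_R^{-1}\vf\delta_R$ converge to the identity, at the rate $R^{-\kappa}$ on $\mathbb B_3$. In particular, $\vf$ preserves orientation, so $A\in\mathcal C_K$ for some $K$. The integrals $\int_{\mathbb B_3}|A\circ\delta_R|^\nu$ are bounded, because $|A|^\nu\le CJ$. So Lemma \ref{cacc} gives
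\[
e(R):=R^{-\nu}\int_{\mathbb B_R}\Phi(A)\le CR^{-\kappa}\qquad\text{for large }R.
\]

We must show that $e\equiv0$. Suppose not. For large $k$ let $R_k$ be a maximum point of $R^{\kappa/2}e(R)$ on $[k,\infty)$, and put $\e_k^2=e(R_k)>0$. Let $\vf_k$ be the map $\delta_{R_k}^{-1}\vf\delta_{R_k}$ followed by a left translation, chosen so that $\psi_k(x)=\vf_k(x)-x$ has mean zero on $\mathbb B_1$. This translation is found layer by layer and tends to the identity. So $\psi_k\to0$ locally uniformly. By the choice of $R_k$, the differentials $A_k$ of $\vf_k$ satisfy
\begin{equation}\label{growth}
\int_{\mathbb B_1}\Phi(A_k)=\e_k^2,\qquad\int_{\mathbb B_T}\Phi(A_k)\le T^{\nu-\kappa/2}\e_k^2\quad(T\ge1).
\end{equation}

By \eqref{contact},
\begin{equation}\label{psieq}
X_i\psi_k=\sum_j(A_k-I)_{ji}\,X_j\circ\vf_k+(X_i\circ\vf_k-X_i).
\end{equation}
The $\g_p$-component of $X_i$ depends only on the coordinates in the layers below $p$. Apply the Poincar\'e inequality \cite{jerison} to the layers of $\psi_k$ in increasing order. It shows that $\psi_k/\e_k$ and $X_i\psi_k/\e_k$ are bounded in $L^2(\mathbb B_T)$ for each $T$. By the Rellich theorem for horizontal Sobolev spaces \cite{hajkos}, a subsequence of $\psi_k/\e_k$ converges in $L^2_{\rm loc}$ to a vector field $\Psi$, and the horizontal derivatives converge weakly.

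Divide \eqref{psieq} by $\e_k$ and pass to the limit. We get
\[
[X_i,\Psi]=\sum_{j=1}^m(X_i\Psi^j)X_j .
\]
By Lemma \ref{linear}, $\Psi$ is polynomial. By \eqref{growth}, $\int_{\mathbb B_T}|X_i\Psi^j|^2=o(T^\nu)$ for $i,j\le m$, so these polynomials vanish. Hence $\Psi$ commutes with all $X_i$ and is right-invariant. The lowest nonzero layer of a right-invariant field is constant, while $\Psi$ has mean zero on $\mathbb B_1$. Thus $\Psi=0$.

So $\|\psi_k\|_{L^2(\mathbb B_3)}=o(\e_k)$. Now \eqref{caccineq} and \eqref{growth} give
\[
\e_k^2\le C\Bigl(\|\psi_k\|_{L^2(\mathbb B_3)}^2+\e_k\|\psi_k\|_{L^2(\mathbb B_3)}+\e_k^2\sup_{\mathbb B_3}|\psi_k|\Bigr)=o(\e_k^2),
\]
a contradiction. Therefore $A=I$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
By Propositions \ref{reducible} and \ref{coercive} we may assume that $G$ is coercive. Let $f$ be quasisymmetric, normalized by $f(0)=0$. For $g\in G$ put $\vf(y)=f(g\,f^{-1}(y))$. If $y=f(x)$ and $\|x\|\geq1$, then by \eqref{sublin}
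\[
d(\vf(y),y)\le\eta\bigl(C_g\|x\|^{-1/s}\bigr)\,\|y\| .
\]
By (Q1), $\|y\|\le C\|x\|^{1/a}$, and the right side is $O(\|y\|^{1-\kappa})$ for some $\kappa>0$. By Lemma \ref{translation}, $\vf$ is the left translation by $\vf(0)=f(g)$. Hence $f(gx)=f(g)f(x)$. So $f$ is a continuous automorphism. By \eqref{contact} it preserves $\g_1$, so it is graded.
\end{proof}

\section{From the Tanaka symbol to the distribution}\label{transsec}

Let $D$ satisfy the assumptions of Theorem \ref{transfer}, and let $f\colon M\to M'$ be quasiconformal. Fix $q_0\in M$. All points considered below are close to $q_0$ or to $f(q_0)$, and all radii are small.

\subsection{Rescaled maps}

Complete a local frame $X_1,\dots,X_m$ of $D$ by iterated brackets to a frame $X_1,\dots,X_n$ adapted to the flag $\{D^j\}$. Let $w_i\le s$ be the length of the bracket $X_i$. We may take $X_1,\dots,X_m$ orthonormal. Put
\[
\Theta_{q,r}(\xi)=\exp\Bigl(\sum r^{w_i}\xi^iX_i\Bigr)(q),\qquad X_i^{q,r}=r^{w_i}\,\Theta_{q,r}^*X_i,\qquad\Pi=[-1,1]^n .
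\]
We use two standard facts \cite{bellaiche,nsw}.

\begin{enumerate}
\item[(N1)] As $r\to0$ and $q\to\bar q$, the fields $X_i^{q,r}$ converge in $C^\infty_{\rm loc}$ to the left-invariant fields of $G_{\bar q}$ in exponential coordinates. The distances $r^{-1}\Theta_{q,r}^*d$ converge locally uniformly to the distance of $G_{\bar q}$.
\item[(N2)] The box $\Theta_{q,r}(\Pi)$ lies between the balls of radii $cr$ and $Cr$ centered at $q$. Two points at distance $\varrho$ are joined by a bounded number of arcs of integral curves of $X_1,\dots,X_m$, each of length at most $C\varrho$.
\end{enumerate}

Make the same construction on $M'$, marking its objects by primes. There we choose functions $y^j$ and the frame of $D'$ so that $X_i'y^j=\delta_i^j$. Brackets of this frame annihilate the $y^j$. So the coordinates of weight one in the chart $\Theta'_{p,R}$ are $(y^j-y^j(p))/R$. Put
\[
R(q,r)=\max_{d(q,q')\le r}d'(f(q),f(q')),\qquad f_{q,r}=\bigl(\Theta'_{f(q),R(q,r)}\bigr)^{-1}\circ f\circ\Theta_{q,r}.
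\]

Let $q_k\to\bar q$ and $r_k\to0$. By quasisymmetry and (N1), a subsequence of $f_{q_k,r_k}$ converges locally uniformly, together with the inverse maps. The limit is a quasisymmetric homeomorphism $L\colon G_{\bar q}\to G'_{f(\bar q)}$ fixing $0$. By (Q2) the two groups are isomorphic. So, by assumption, \emph{$L$ is a graded isomorphism}. In particular it is linear.

It follows that $R(q,\theta r)/R(q,r)\to\theta$ as $r\to0$, uniformly in $q$, for each fixed $\theta>0$. Fix $\alpha=3/4$. Iterating with $\theta=1/2$, we get
\begin{equation}\label{holder}
R(q,r)\le Cr^\alpha,\qquad R(q',r')\le C(r'/r)^\alpha R(q,r)\quad\text{if } d(q,q')\le r,\ r'\le r .
\end{equation}

In any chart on $M'$, integration along a shortest horizontal path gives
\[
p'-p=\sum_jX_j'(p)\bigl(y^j(p')-y^j(p)\bigr)+O\bigl(d'(p,p')^2\bigr).
\]
Let $\gamma$ be a smooth horizontal curve in $M$ and $c=f\circ\gamma$. By \eqref{holder}, $c$ is $\alpha$-H\"older for $d'$, and $2\alpha>1$. Summing over fine partitions gives
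\begin{equation}\label{young}
c(t)-c(0)=\sum_j\int_0^tX_j'(c)\,d(y^j\circ c).
\end{equation}
The integrals are those of Young \cite{young}. Recall that $(g,h)\mapsto\int_0^{\,\cdot}g\,dh$ is a bounded bilinear map $C^\beta\times C^\beta\to C^\beta$ for $1/2<\beta<1$.

\subsection{Approximation by polynomials}

Fix an integer $N\ge2$. Define
\[
E(q,r)=\min_h\ \sup_\Pi|f_{q,r}-h|,\qquad E^*(q,r)=\sup\{E(q',r'):\ d(q,q')\le r,\ r'\le r\},
\]
where $h$ runs over polynomial maps of degree at most $N+s$. Since all limits $L$ are linear, $E^*(q,r)\to0$ uniformly as $r\to0$.

\begin{lemma}\label{decay}
There is $\theta\in(0,1/2)$ such that for all $q$ close enough to $q_0$ and all small $r$,
\begin{equation}\label{decayineq}
E(q,\theta r)\le\theta^N\bigl(E^*(q,r)+r^N\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Consider an arbitrary sequence $q\to q_0$, $r\to0$. We omit its index and pass to subsequences freely. Put $R=R(q,r)$, $F=f_{q,r}$ and $\e=E^*(q,r)+r^N$. Let $h$ be a best approximating polynomial for $F$, and let $\psi=F-h$. Then $|\psi|\le\e$ on $\Pi$. Both $F$ and $h$ converge to a graded isomorphism $L$.

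\emph{Step 1. Almost polynomial maps.} Call a sequence of maps \emph{almost polynomial} if it has the form $p+o(r^N)$ in $C^1$ on bounded sets. Here the polynomials $p$ have bounded coefficients, and their degree is bounded in terms of $N$ and $s$. Sums, products, compositions and primitives of such sequences are again almost polynomial. By equivalence of norms on a space of polynomials we have:
\begin{quote}
$(**)$ An almost polynomial sequence which is $O(\e)$ on a fixed open set is $O(\e)$ in $C^1$ on bounded sets. After division by $\e$, a subsequence of it converges to a polynomial.
\end{quote}

Consider the fields $X_i^{q,r}$ and the maps
\[
\Gamma(\xi,\xi')=\exp\Bigl(\sum\xi'^{\,i}X_i^{q,r}\Bigr)(\xi)=\Theta_{q,r}^{-1}\,\Theta_{q',r}(\xi'),\qquad q'=\Theta_{q,r}(\xi).
\]
Each of their components has the form $r^{-w}g\circ\delta_r$, with $g$ smooth and depending smoothly on $q$. By (N1) it stays bounded as $r\to0$. So Taylor's formula shows that these fields and maps are almost polynomial. The same holds for the rescaled fields on $M'$, since $R^{2N}=o(r^N)$ by \eqref{holder}.

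Fix a small Euclidean ball $U\subset\Pi$ centered at $0$, depending only on $D$ and $q_0$, such that eventually $\Gamma(U\times U)\subset\Pi$ and $\Theta_{q,r}(U)$ has diameter at most $r$.

\emph{Step 2. On $U$ the components $\psi^1,\dots,\psi^m$ are $\alpha$-H\"older with constant $C\e$, for the distance $r^{-1}\Theta_{q,r}^*d$.} Put $u=(y^1,\dots,y^m)\circ f$ and
\[
p=u(q)+R\,(h^1,\dots,h^m)\circ\Theta_{q,r}^{-1}.
\]
Fix $q'\in\Theta_{q,r}(U)$ and put $r_j=2^{-j}r$. Define $p_j$ in the same way from a best approximation of $f_{q',r_j}$. By \eqref{holder},
\[
|u-p_j|\le C\e\,2^{-j\alpha}R\quad\text{on }\Pi_j:=\Theta_{q',r_j}(\Pi).
\]

The map $R^{-1}(p_0-p)\circ\Theta_{q',r}$ is almost polynomial and is $O(\e)$ on $U$, uniformly in $q'$. By $(**)$, the horizontal gradient of $p_0-p$ on $\Pi_0$ is at most $C\e R/r$. The difference $p_{j+1}-p_j$ is a polynomial of degree at most $N+s$ in the chart $\Theta_{q',r_j}$. It is $O(\e2^{-j\alpha}R)$ on $\Pi_{j+1}$, so its horizontal gradient on $\Pi_j$ is at most $C\e2^{-j\alpha}R/r_j$.

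Since $\alpha<1$, these bounds grow geometrically in $j$. Hence the gradient of $p_j-p$ on $\Pi_j$ is also at most $C\e2^{-j\alpha}R/r_j$. By (N2), the oscillation of $u-p$ on the ball of radius $cr_j$ about $q'$ is at most $C\e2^{-j\alpha}R$. This is the claim.

\emph{Step 3. The linearized equation.} In this step $X_i$ and $X_j'$, $1\le i,j\le m$, denote the rescaled fields. The failure of $h$ to be contact is measured by the almost polynomial maps
\[
\omega_i=X_ih-\sum_j(X_ih^j)\,X_j'\circ h .
\]
Along an integral curve $\gamma$ of $X_i$ in $U$, formula \eqref{young} gives
\begin{equation}\label{along}
\psi(\gamma(t))-\psi(\gamma(0))=\sum_j\int_0^t\bigl(X_j'(F)-X_j'(h)\bigr)\,dh^j+\sum_j\int_0^tX_j'(F)\,d\psi^j-\int_0^t\omega_i\,d\tau .
\end{equation}
By \eqref{holder}, $F\circ\gamma$ is bounded in $C^\alpha$. So by Step 2 the two sums are $O(\e|t|^\alpha)$. The left side is $O(\e)$, and hence so is the last integral. As a function of $(t,\gamma(0))$ this integral is almost polynomial. By $(**)$, $\omega_i=O(\e)$, and we may assume that $\omega_i/\e$ converges to a polynomial map $\bar\omega_i$.

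Now \eqref{along} shows that all components of $\psi/\e$ are uniformly $\alpha$-H\"older along the integral curves of the $X_i$. By (N2) they are equicontinuous on a smaller ball $U'$, which again depends only on $D$ and $q_0$. So we may assume that $\psi/\e\to\Psi$ uniformly on $U'$, with $|\Psi|\le1$. Along the integral curves the convergence holds in $C^\beta$ for $1/2<\beta<\alpha$.

Divide \eqref{along} by $\e$ and pass to the limit. For the limiting left-invariant fields we obtain, in the weak sense,
\[
X_i\Psi=\sum_j(X_iL^j)\,(dX_j'\circ L)\,\Psi+\sum_j(X_i\Psi^j)\,X_j'\circ L-\bar\omega_i .
\]
This says that the vector field $\Xi=\Psi\circ L^{-1}$ satisfies $[L_*X_i,\Xi]=-\bar\omega_i\circ L^{-1}$ modulo horizontal fields. By Lemma \ref{linear}, $\Psi$ is a polynomial. Its degree is bounded independently of the sequence.

\emph{Step 4. The choice of $\theta$.} Let $\Psi_0$ be the Taylor polynomial of $\Psi$ at $0$ of degree $N+s$. If $\delta_\theta\Pi\subset U'$, then
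\[
|\Psi-\Psi_0|\le C_0\theta^{N+s+1}\quad\text{on }\delta_\theta\Pi ,
\]
where $C_0$ depends neither on $\theta$ nor on the sequence. We have $f_{q,\theta r}=\delta_\lambda\circ F\circ\delta_\theta$, where $\lambda=R/R(q,\theta r)\to1/\theta$. Approximating $F$ by $h+\e\Psi_0$, we get
\[
E(q,\theta r)\le\bigl(C_0\theta^{N+1}+o(1)\bigr)\e .
\]
Fix $\theta<1/2$ with $\delta_\theta\Pi\subset U'$ and $C_0\theta<1$. Then every sequence $q\to q_0$, $r\to0$ has a subsequence satisfying \eqref{decayineq}. This proves the lemma.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{transfer}]
For small $\varrho$ put
\[
E_j=\sup\{E(q,r):\ r\le\theta^j\varrho,\ d(q,q_0)\le\varrho+2\theta^j\varrho\}.
\]
Lemma \ref{decay} gives $E_{j+1}\le\theta^N(E_j+\theta^{jN})$, so $E_j\le(E_0+j)\theta^{jN}$. Hence $E(q,r)\le Cr^{N-1}$ for $q$ near $q_0$.

Use fixed smooth coordinates on $M$ and $M'$. On the box $\Theta_{q,r}(\Pi)$, the map $f$ is within $Cr^{N-1}$ of the smooth map $\Theta'_{f(q),R}\circ h\circ\Theta_{q,r}^{-1}$. The derivatives of order $j$ of the latter map are $O(r^{-sj})$. The box contains the Euclidean ball of radius $t=r^{2s}$ about $q$. On this ball, replace the smooth map by its Taylor polynomial of degree $N$. The additional error is $O(r^{s(N+1)})$.

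Thus on every small Euclidean ball of radius $t$ near $q_0$, the map $f$ is within $Ct^{(N-1)/(2s)}$ of a polynomial of degree at most $N$. By Campanato's characterization of H\"older spaces \cite{campanato}, $f$ is of class $C^l$ near $q_0$ for every integer $l<(N-1)/(2s)$. Since $N$ and $q_0$ are arbitrary, $f$ is smooth. By \eqref{young} it sends horizontal curves to horizontal curves.

The symbols of $D'$ are isomorphic to those of $D$ at the corresponding points. So the same argument applies to $f^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{conj}]
The groups of Theorem \ref{liouville} are of finite type, so Theorem \ref{main} follows from Theorems \ref{liouville} and \ref{transfer}. These groups are exactly the rigid ones among the two-generated and the free Carnot groups, which gives the regularity conjecture for these two classes.

Affine maps are bi-Lipschitz, so Theorem \ref{liouville} gives Xie's conjecture for the same groups. The only remaining groups to which that conjecture applies are those of Goursat type and of dimension at least $4$. They have an invariant horizontal line, so (Q3) applies.
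\end{proof}

\begin{remark}
Sections \ref{degsec} and \ref{transsec}, and the argument of section \ref{liousec}, do not use any restriction on the rank. They show that the conclusion of Theorem \ref{main} holds for every distribution whose symbols are coercive and of finite type. Coercivity is a finite-dimensional condition on the action of $G_0$ on $\g$. We do not prove the regularity conjecture for all rigid groups. By Theorem \ref{transfer}, it would be enough to show that their global quasisymmetric homeomorphisms are affine.
\end{remark}

\end{document}
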